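\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\hh}{\mathfrak h}

\begin{document}

\title{Hydrodynamic limit and KPZ fluctuations of\\ an inhomogeneous multi-species TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the exclusion process in which species $a$ overtakes species $b>a$ at rate $x_a-y_b$. This family contains the two-species TASEP with three arbitrary positive rates. We prove that the densities converge, for all times and through shocks, to a solution of a coupled hyperbolic system of conservation laws. No viscosity is added to the dynamics. The limit is given by a variational formula and satisfies Oleinik's entropy condition. We also prove that every normal mode has Kardar--Parisi--Zhang fluctuations, with the Baik--Rains law for independent initial data and the GOE Tracy--Widom law for periodic data.
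\end{abstract}

\section{Introduction}

The derivation of Euler equations from a microscopic dynamics is a central problem of non-equilibrium statistical mechanics. For the totally asymmetric simple exclusion process (TASEP), and for other attractive systems with one conserved quantity, it is solved for all times \cite{Rost,Rez,Sep}. With several conserved quantities, monotonicity is generally lost. The relative entropy method \cite{Yau,TV} then works only until the first shock. Fritz and T\'oth \cite{FT} went past shocks for a two-species model that leads to the Leroux system. They added a stirring whose rate diverges with the size of the system, and obtained convergence along subsequences. For fluctuations, nonlinear fluctuating hydrodynamics \cite{vB,Spohn} predicts that each genuinely nonlinear normal mode belongs to the Kardar--Parisi--Zhang (KPZ) class. This was tested numerically on the two-species TASEP in \cite{FSS}. Chen, de Gier, Hiki, Sasamoto and Usui \cite{CGHSU} confirmed it for a crossing probability, with special rates and a special initial condition.

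Exclusion processes with species-dependent rates are natural models for these questions. Arita and Mallick \cite{AM} obtained a matrix product form for the stationary state of the process with rates $x_a$, which was introduced in \cite{LW,AL}. Cantini \cite{C16} showed that the more general rates $x_a-y_b$ are integrable. For two species and holes this form imposes no restriction, and one recovers the totally asymmetric case of the model of Arndt, Heinzel and Rittenberg \cite{AHR}. Its stationary currents were computed in \cite{C08}. Assuming local equilibrium, Cantini and Zahra \cite{CZ} solved the Riemann problem for the resulting equations and found agreement with simulations.

Here we prove the hydrodynamic limit for the rates $x_a-y_b$, for any number of species and for all times. To our knowledge, no fully coupled, genuinely nonlinear system had been derived past shocks from a lattice gas without added viscosity. We also prove the KPZ prediction for the one-point law of each normal mode.

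The proofs use no information about stationary states. We divide the species into a low and a high group. Exchanges between the groups form a last passage percolation, and exchanges inside a group permute its rows or its columns. Such permutations do not change the law of the passage time. This is the interchangeability of queues found by Weber \cite{Weber}; see \cite{PS,BEMSS} for recent uses. Each way of dividing the species thus gives one equation for the macroscopic state. A lattice argument shows that these equations together determine it.

Section \ref{sec:def} defines the model and states the results. Section \ref{sec:sort} compares the process with last passage percolation. The hydrodynamic limit is proved in section \ref{sec:hydro} and the fluctuation result in section \ref{sec:fluct}. Section \ref{sec:conc} lists some open questions. Two statements about last passage percolation are proved in the appendices.

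\section{Definition of the model and results}\label{sec:def}

Each site $i\in\Z$ carries a value $\eta_i\in\{1,\dots,N+1\}$. Neighboring values are exchanged according to
\begin{equation}
a\ b\ \to\ b\ a\qquad\text{with rate } x_a-y_b\qquad(a<b),
\end{equation}
and all these rates are assumed positive. The model of \cite{AM} has $y_b=0$. We suppose that every species occurs infinitely often in both directions. This is harmless, since information travels at finite speed.

Let $e_a$ be the basis vectors of $\R^{N+1}$, and call bond $i$ the pair of sites $i,i+1$. The height $h(i,t)\in\Z^{N+1}$ satisfies
\[
h(i,t)-h(i-1,t)=e_{\eta_i(t)},\qquad \sum_a h_a(i,t)=i ,
\]
and an exchange $ab\to ba$ at bond $i$ adds $e_b-e_a$ to $h(i,t)$. Thus $h_a(i,0)-h_a(i,t)$ is the integrated current of species $a$. Inequalities between vectors are componentwise. The letters $C$ and $\kappa$ denote positive constants that may change from line to line.

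\subsection{The currents}

For $1\le k\le N$ and $D\in\R^{N+1}$ we set
\begin{equation}
f_k(D;z)=\sum_{a\le k}\frac{D_a}{x_a-z}+\sum_{b>k}\frac{D_b}{y_b-z},
\qquad z\in I_k=\Big(\max_{b>k}y_b,\ \min_{a\le k}x_a\Big).
\end{equation}
Primes on $f_k$ denote derivatives in $z$. The derivative $f_k'(D;z)$ is increasing in every $D_a$. Both endpoints of $I_k$ are non-increasing in $k$.

For a probability vector $\rho$, the function $f_k(\rho;\cdot)$ is strictly increasing. Let $\Omega$ be the set of $\rho$ for which it has a zero $z_k(\rho)\in I_k$ for every $k$. This set contains every $\rho$ with positive components, and $\rho_1,\rho_{N+1}>0$ on $\Omega$. We have
\begin{equation}\label{eq:order}
z_k(\rho)\ge z_{k+1}(\rho),\qquad\text{strictly if }\rho_{k+1}>0 .
\end{equation}
Indeed, if $z_k\le z_{k+1}$, both points lie in $I_k\cap I_{k+1}$, and $0=f_{k+1}(\rho;z_{k+1})\ge f_k(\rho;z_{k+1})\ge0$. This forces $\rho_{k+1}=0$ and $z_k=z_{k+1}$.

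\begin{lemma}\label{lem:lin}
If $z_k\in I_k$ and $z_1\ge\dots\ge z_N$, the linear map $D\mapsto\big(\sum_aD_a,\ f_1(D;z_1),\dots,f_N(D;z_N)\big)$ is invertible.
\end{lemma}

\begin{proof}
Since $1/(w-z)$ increases with $z$ away from its pole, we have for $1<a\le N$
\begin{equation}\label{eq:sign}
f_a(e_b;\zeta')\le f_{a-1}(e_b;\zeta)\qquad(b\ne a,\ \zeta\in I_{a-1},\ \zeta'\in I_a,\ \zeta\ge\zeta').
\end{equation}
Put $Q_{ab}=f_{a-1}(e_b;z_{a-1})-f_a(e_b;z_a)$, with $f_0=f_{N+1}=0$. The columns of $Q$ sum to zero, its off-diagonal entries are non-negative, and $Q_{1b}>0$ for $b>1$. So $Q$ generates a Markov chain in which every state leads to the state $1$. Its kernel is spanned by a probability vector, and therefore contains no nonzero vector of sum zero.
\end{proof}

For $\rho\in\Omega$ we define the current $J(\rho)\in\R^{N+1}$ and the speeds $\lambda_k(\rho)$ by
\begin{equation}\label{eq:J}
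\sum_aJ_a=0,\qquad f_k(J;z_k)=1,\qquad \lambda_k=\frac{f_k'(J;z_k)}{f_k'(\rho;z_k)}\qquad(1\le k\le N).
\end{equation}
The hydrodynamic equation will be
\begin{equation}\label{eq:pde}
\partial_t\rho+\partial_\xi J(\rho)=0 .
\end{equation}
Differentiating $f_k(\rho;z_k)=0$ and $f_k(J;z_k)=1$ shows that smooth solutions satisfy $\partial_tz_k+\lambda_k\partial_\xi z_k=0$. So the $z_k$ are Riemann invariants. Their level sets are hyperplanes, which means that \eqref{eq:pde} is of Temple class.

\subsection{Two examples}

For $N=2$, let the rates of $12\to21$, $13\to31$ and $23\to32$ be $\beta$, $1$ and $\alpha$. We take $x_1=1$, $x_2=\alpha$, $y_2=1-\beta$ and $y_3=0$. With $v=z_1+z_2-1$, the solution of \eqref{eq:J} is
\[
J_1=(1-z_1)(1-z_2)+v\rho_1,\qquad J_2=v\rho_2,\qquad J_3=-z_1z_2+v\rho_3 .
\]
These are the currents of \cite{C08,CZ}.

For the rates $x_a-x_b$, product measures are stationary \cite{Kar}, and $J_a=\rho_a(x_a-\sum_b\rho_bx_b)$. When $x=(1,0,-1)$, the variables $u=\rho_1-\rho_3$ and $\rho_2$ obey the Leroux system
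\[
\partial_t\rho_2=\partial_\xi(\rho_2u),\qquad \partial_tu=\partial_\xi(\rho_2+u^2).
\]
Up to a reflection, this is the model of \cite{FT} with the stirring removed.

\subsection{Statement of the results}

Let $\rho^0$ be a measurable function on $\R$ with values in a compact subset of $\Omega$. Any profile whose densities are bounded away from zero is allowed. Let $M$ be a primitive of $\rho^0$ with $\sum_aM_a(p)=p$. For a small $\delta>0$ we set
\begin{equation}\label{eq:K}
K_k=\big[\inf z_k(\rho^0)-\delta,\ \sup z_k(\rho^0)+\delta\big]\subset I_k .
\end{equation}

\begin{theorem}\label{thm:hydro}
Consider processes $h^L$ such that $L^{-1}h^L(\lfloor Lp\rfloor,0)\to M(p)$ in probability for every $p$.
\begin{itemize}
\item[(i)] For $\xi\in\R$ and $t>0$, exactly one vector $m=m(\xi,t)$ with $\sum_am_a=\xi$ can be written as $m_a=M_a(p_a)$, with $p_1\le\dots\le p_{N+1}$ and
\begin{equation}\label{eq:var}
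\max_{p_k\le q\le p_{k+1}}\ \min_{z\in K_k}\ f_k\big(M(q)-m;z\big)=t\qquad(1\le k\le N).
\end{equation}
\item[(ii)] $L^{-1}h^L(\lfloor L\xi\rfloor,Lt)\to m(\xi,t)$ in probability, uniformly on compact sets, where $m(\cdot,0)=M$.
\item[(iii)] The function $m$ is Lipschitz, and $\rho=\partial_\xi m$ is a weak solution of \eqref{eq:pde} with initial value $\rho^0$. Each $z_k(\rho)$ stays between the infimum and the supremum of $z_k(\rho^0)$. For $t>0$ and almost all $\xi<\xi'$,
\begin{equation}\label{eq:oleinik}
z_k(\rho(\xi',t))-z_k(\rho(\xi,t))\le C\,(\xi'-\xi)/t .
\end{equation}
\end{itemize}
\end{theorem}

Inequality \eqref{eq:oleinik} is Oleinik's entropy condition in the form used for Temple systems \cite{BG}. Some restriction on the boundary of the simplex is necessary, because a single particle of a species of density zero can create a shock \cite{Mal}.

Now fix a constant $\rho$ with positive components and an index $k$. The $k$th normal mode and its two constants are
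\[
\Phi(i,t)=f_k\big(h(i,t);z_k\big)+t,\qquad \chi=f_k'(\rho;z_k),\qquad \sigma=\tfrac12f_k''(J-\lambda_k\rho;z_k).
\]
We shall see that $\sigma>0$. Put $\hh_t(X)=t^{-1/3}\Phi(\lfloor 2Xt^{2/3}/\chi\rfloor,0)$.

\begin{theorem}\label{thm:kpz}
Suppose that $h(0,0)=0$ and that $h(j,0)-\rho j=O(|j|^{0.501})$ almost surely. Suppose that $\hh_t$ converges in law, uniformly on compact sets, to a continuous process $\hh$, and that $\sup_X(\hh_t(X)-|X|)$ is tight. Then $t^{-1/3}\Phi(\lfloor\lambda_kt\rfloor,t)$ converges in law to
\begin{equation}\label{eq:limit}
\max_{X\in\R}\big\{\hh(X)+\sigma^{1/3}\mathcal A(\sigma^{-2/3}X)-X^2/\sigma\big\},
\end{equation}
where $\mathcal A$ is an Airy$_2$ process independent of $\hh$.
\end{theorem}

If the $\eta_i(0)$ are independent with law $\rho$, then $\Phi(\cdot,0)$ is a centered random walk whose steps have variance $\chi$. So $\hh$ is a Brownian motion of variance $2$, and $(\sigma t)^{-1/3}\Phi(\lfloor\lambda_kt\rfloor,t)$ converges to the Baik--Rains law \cite{CFS}. For the rates $x_a-x_b$ this is the stationary process. If the initial configuration is periodic, then $\hh=0$, and the limit is $2^{-2/3}$ times a GOE Tracy--Widom variable \cite{J03}.

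\section{Comparison with last passage percolation}\label{sec:sort}

In this section $k$ is fixed. The species $a\le k$ are called \emph{low} and the others \emph{high}. Let
\[
\cC_k=\{D:\ D_a\ge0\text{ for }a\le k,\ D_b\le0\text{ for }b>k\}.
\]
We write $[D]_k$ for the vector obtained from $D$ by replacing the components of the wrong sign by $0$. The notation $D'\preceq D$ means that $D'$ and $[D]_k-D'$ both belong to $\cC_k$.

Given a compact interval $K_k\subset I_k$, set $\Gamma_k(D)=\min_{z\in K_k}f_k(D;z)$. This function is concave and Lipschitz on $\R^{N+1}$. For $D\in\cC_k$, both $f_k$ and $f_k''$ lie between $\kappa|D|$ and $C|D|$ on $K_k$. Hence, for $D\in\cC_k\setminus\{0\}$, the minimizer $\zeta_k(D)$ is unique, and $\Gamma_k$ is differentiable at $D$ with differential $f_k(\,\cdot\,;\zeta_k(D))$.

\subsection{Sorting time of a word}

Let $W$ be a word in the letters $1,\dots,N+1$. An \emph{active pair} is a low letter $a$ immediately followed by a high letter $b$. Let active pairs be exchanged at rate $x_a-y_b$, with no other moves, and let $T(W)$ be the time at which no active pair is left. The function $u(W,r)=\PP(T(W)>r)$ satisfies
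\begin{equation}\label{eq:back}
\partial_ru(W,r)=\sum_{\text{active pairs }ab}(x_a-y_b)\big(u(W',r)-u(W,r)\big),
\end{equation}
where $W'$ is the word after the exchange.

As for the usual TASEP, $T(W)$ is a last passage time. The rows are the low letters, read from right to left. The columns are the high letters, read from left to right. There is a cell for each low letter $a$ standing to the left of a high letter $b$, with an independent exponential weight of rate $x_a-y_b$. Then $T(W)$ is the largest weight of a chain of cells that is weakly increasing in both coordinates. In particular $u(W,r)$ does not increase when we delete a letter or exchange an active pair.

A \emph{cut} of $W$ is a place between two letters. The low letters to its left and the high letters to its right form a rectangle of cells, and every chain lies in one such rectangle. So $T(W)$ is the maximum of the passage times of these rectangles.

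\begin{lemma}\label{lem:swap}
The law of $T(W)$ does not change when two adjacent low letters, or two adjacent high letters, are exchanged.
\end{lemma}

This fact is known \cite{Weber,BEMSS}. We include a proof based on the involution of Lascoux and Sch\"utzenberger \cite{LS}.

\begin{proof}
Two adjacent low letters $a,a'$ give consecutive rows with the same columns $b_1,b_2,\dots$. Their weights $u_j,v_j$ enter $T(W)$ only through the numbers
\[
g_{ij}=\max_{i\le l\le j}(u_i+\dots+u_l+v_l+\dots+v_j).
\]
First take geometric weights, with joint probability proportional to
\[
\exp\Big(-\varepsilon\Big[x_a\sum_j u_j+x_{a'}\sum_j v_j-\sum_jy_{b_j}(u_j+v_j)\Big]\Big).
\]
Form a string whose $j$th block consists of $u_j$ closing brackets followed by $v_j$ opening brackets, and match brackets as usual. Then $g_{ij}$ is the total length of the blocks $i,\dots,j$ minus the number of matched pairs contained in them.

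The unmatched brackets are $r$ closing ones followed by $s$ opening ones. Replace them by $s$ closing ones followed by $r$ opening ones. This involution keeps the matched pairs. Hence it keeps the form and the length of each block, and all the $g_{ij}$. It exchanges $\sum u_j$ and $\sum v_j$. The law of $(g_{ij})$ is therefore symmetric in $x_a,x_{a'}$. Multiply the weights by $\varepsilon$ and let $\varepsilon\to0$. Columns are treated in the same way.
\end{proof}

For an integer vector $D\in\cC_k$, let $G(D)$ be the passage time of a rectangle with $|D_a|$ letters $a$ for each $a$. By Lemma \ref{lem:swap}, its law does not depend on the order of the rows and columns. The following bounds are proved in appendix \ref{app:tails}.

\begin{lemma}\label{lem:tails}
Let $z\in K_k$ and $L,r\ge1$.
\begin{itemize}
\item[(a)] If $|D|\le L$, then $\PP\big(G(D)\ge f_k(D;z)+rL^{1/3}\big)\le Ce^{-\kappa r}$.
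\item[(b)] If $D'\preceq D$ is a real vector with $|D'|\le L$ and $f_k'(D';z)=0$, then $\PP\big(G(D)\le f_k(D';z)-rL^{1/3}\big)\le Ce^{-\kappa r}$.
\end{itemize}
\end{lemma}

\subsection{Two words attached to a configuration}

Fix a target $m\in\Z^{N+1}$. We attach two words to a height function $h$.

Give the particle of species $a$ at site $i$ the label $h_a(i)$. Particles keep their labels when they move. The word $W^-$ is the subword of $\eta$ formed by the low letters $a$ with label $>m_a$ and the high letters $b$ with label $\le m_b$. It has finitely many cells, and its rectangle at bond $j$ has vector $[h(j)-m]_k$.

The \emph{window} is the set of bonds $j$ with $h(j)-m\in\cC_k$. Since $h$ is increasing, it is a finite interval $[i_-,i_+]$, possibly empty. If it is empty, $W^+$ is the empty word. Otherwise
\[
W^+=U\,\eta_{i_-+1}\cdots\eta_{i_+}\,V .
\]
Here $U$ consists of $h_a(i_-)-m_a+1$ letters $a$ for each low $a$, and $V$ consists of $m_b-h_b(i_+)+1$ letters $b$ for each high $b$. The order inside $U$ and $V$ is irrelevant by Lemma \ref{lem:swap}. The rectangle of $W^+$ at a bond $j$ of the window has vector $h(j)-m$, with one more letter of each species. Every chain lies in one of these rectangles.

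Let $W_s^\pm$ be the words attached to $h(\cdot,s)$. The next proposition is the key step.

\begin{proposition}\label{prop:comp}
For any deterministic initial configuration and $0\le s\le r$,
\begin{equation}\label{eq:comp}
\EE\,u(W_s^+,r-s)\le u(W_0^+,r),\qquad \EE\,u(W_s^-,r-s)\ge u(W_0^-,r).
\end{equation}
In particular, for any bond $i$,
\begin{equation}\label{eq:hit}
\PP\big(h(i,t)=m\big)\le\min\big\{\PP(T(W_0^+)>t),\ \PP(T(W_0^-)\le t)\big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the generator of the exclusion process. The finite part of either word that carries cells never gets longer, so $u(W^\pm,r)$ changes at a bounded total rate. By Dynkin's formula it suffices to show
\[
\mathcal Gu(W^-,r)\ge\partial_ru(W^-,r),\qquad \mathcal Gu(W^+,r)\le\partial_ru(W^+,r).
\]

An exchange modifies $W^-$ only if both particles belong to it, and they are then adjacent in $W^-$. If both are low or both are high, $u$ is unchanged by Lemma \ref{lem:swap}. So $\mathcal Gu(W^-,r)$ is the part of the sum \eqref{eq:back} coming from the active pairs that are adjacent in $\eta$. The omitted terms are non-positive, which gives the first inequality.

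We turn to $W^+$. An exchange $ab\to ba$ at bond $i$ modifies only $h(i)$, which becomes $h(i-1)+e_b=h(i+1)-e_a$. If $i$ is in the window after the exchange, then so is $i-1$ when $b$ is high, and so is $i+1$ when $b$, and hence $a$, is low. Thus an empty window stays empty, and nothing changes unless $i_--1\le i\le i_++1$.

Because $i_--1$ is not in the window, the letter $a=\eta_{i_-}$ is low and $h_a(i_-)=m_a$. Likewise $b=\eta_{i_++1}$ is high and $h_b(i_+)=m_b$. We order $U$ so that it ends with $\eta_{i_-}$, and $V$ so that it begins with $\eta_{i_++1}$. The active pairs of $W^+$ are then exactly the active pairs of $\eta$ at the bonds of the window. The possible exchanges are the following.
\begin{itemize}
\item $i_-<i<i_+$. The window is unchanged, and the same exchange takes place in $W^+$.
\item $i=i_--1$. Both letters are low. Either nothing changes, or the window gains one bond and one letter passes from $U$ to the middle part. So $u$ is unchanged.
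\item $i=i_-<i_+$. The window loses the bond $i_-$. If $\eta_{i_-+1}$ is low, it passes into $U$, and $u$ is unchanged. If it is high, the pair is active, and this letter is deleted from $W^+$.
\item $i=i_++1$ or $i=i_+>i_-$. These cases are symmetric to the previous two.
\item $i=i_-=i_+$. The pair is active, and the window becomes empty.
\end{itemize}
Hence the exchange of an active pair produces the word $W'$ of \eqref{eq:back} or a subword of it. Every other exchange leaves $u$ unchanged. This gives the second inequality.

If $h(i,t)=m$, then $W_t^-$ has no cell, while $W_t^+$ has at least one. So \eqref{eq:hit} follows from \eqref{eq:comp} with $s=r=t$.
\end{proof}

\begin{proposition}\label{prop:micro}
Fix compact intervals $K_k\subset I_k$. For any initial configuration, any bond $i$ and $t\ge1$, the following holds with probability at least $1-C\exp(-t^{0.005})$. The vector $m=h(i,t)$ satisfies $|m-h(i,0)|\le Ct$, and for every $k$:
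\begin{itemize}
\item[(A)] there is $j$ with $h(j,0)-m\in\cC_k$ and $\Gamma_k(h(j,0)-m)\ge t-t^{0.34}$;
\item[(B)] if $D\preceq h(j,0)-m$ for some $j$, and $f_k'(D;z)=0$ with $z\in K_k$, then $f_k(D;z)\le t+t^{0.34}$.
\end{itemize}
\end{proposition}

\begin{proof}
The number of exchanges at bond $i$ is dominated by a Poisson variable. This gives the first claim and leaves $O(t^N)$ possible values of $m$. We fix one of them.

Suppose (A) fails. Every bond of the initial window then has $|h(j,0)-m|\le Ct$, so there are $O(t)$ such bonds. Lemma \ref{lem:tails}(a), applied to their rectangles, gives $\PP(T(W_0^+)>t)\le Ct\exp(-\kappa t^{0.006})$.

Suppose (B) fails. After multiplying $D$ by a number smaller than $1$, we have $f_k(D;z)=t+t^{0.34}$, and so $|D|\le Ct$. Lemma \ref{lem:tails}(b) gives $\PP(T(W_0^-)\le t)\le C\exp(-\kappa t^{0.006})$.

We conclude by summing \eqref{eq:hit} over these values of $m$.
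\end{proof}

\section{The hydrodynamic limit}\label{sec:hydro}

We now prove Theorem \ref{thm:hydro}, with $K_k$ given by \eqref{eq:K}. By \eqref{eq:order}, both endpoints of $K_k$ are non-increasing in $k$. The slopes of $M_1$ and $M_{N+1}$ are bounded away from zero.

\subsection{Limit points}\label{sec:limit}

Fix $\xi$ and $t>0$. Consider a sequence of realizations for which the rescaled initial heights converge to $M$ locally uniformly, and for which the conclusion of Proposition \ref{prop:micro} holds at bond $\lfloor L\xi\rfloor$ and time $Lt$. Let $m$ be a limit point of $L^{-1}h^L(\lfloor L\xi\rfloor,Lt)$. We show that $m$ solves the problem in (i). Write $D(p)=M(p)-m$.

The bonds $j$ in (A) are $O(L)$, because $M_1$ and $M_{N+1}$ are unbounded in both directions. Passing to the limit in (A), and applying (B) to $(1-\varepsilon)L[D(p)]_k$, we obtain:
\begin{itemize}
\item[(A$'$)] there is $q$ with $D(q)\in\cC_k$ and $\Gamma_k(D(q))\ge t$;
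\item[(B$'$)] if $g(p,z):=f_k'([D(p)]_k;z)$ vanishes and $z\in K_k$, then $f_k(D(p);z)\le f_k([D(p)]_k;z)\le t$.
\end{itemize}
We claim that
\begin{equation}\label{eq:allp}
\Gamma_k(M(p)-m)\le t\qquad\text{for all }p\in\R .
\end{equation}
This follows from (B$'$) if $g(p,\cdot)$ has a zero in $K_k$. Suppose instead that $g(p,\cdot)<0$ on $K_k$, and take $z=\max K_k$. The function $g(\cdot,z)$ is continuous and tends to $+\infty$ at $+\infty$, so it vanishes at some $p'>p$. Since $f_k(\rho^0;z)>0$, we get
\[
f_k(D(p);z)<f_k(D(p');z)\le t .
\]
If $g(p,\cdot)>0$ on $K_k$, we argue in the same way with $z=\min K_k$ and $p'<p$. This proves \eqref{eq:allp}, with strict inequality in the last two cases.

Let $q_k$ be the largest $q$ as in (A$'$), and put $\zeta_k=\zeta_k(D(q_k))$. By what precedes,
\begin{equation}\label{eq:crit}
f_k(D(q_k);\zeta_k)=t,\qquad f_k'(D(q_k);\zeta_k)=0 .
\end{equation}

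These points satisfy $q_k\le q_{k+1}$. Otherwise $0\le D_{k+1}(q_{k+1})\le D_{k+1}(q_k)\le0$, so $D(q_k)$ also belongs to $\cC_{k+1}$. Then $f_k(D(q_k);\cdot)$ and $f_{k+1}(D(q_k);\cdot)$ are the same rational function. It is convex on an interval containing $I_k\cup I_{k+1}$, with minimum $t$ by \eqref{eq:crit}. So $\Gamma_{k+1}(D(q_k))\ge t$, contrary to the choice of $q_{k+1}$.

We have $M_a(q_{a-1})\le m_a\le M_a(q_a)$, with $q_0=-\infty$ and $q_{N+1}=+\infty$. We can therefore choose $p_a$ between $q_{a-1}$ and $q_a$ with $M_a(p_a)=m_a$. Then $q_k\in[p_k,p_{k+1}]$, and \eqref{eq:var} holds.

\subsection{Uniqueness}

We first record an ordering of the minimizers. Let $k'\in\{k,k+1\}$, and let $D\in\cC_k$ and $D'\in\cC_{k'}$ be nonzero. Then
\begin{equation}\label{eq:zeta}
D\le D'\quad\Longrightarrow\quad\zeta_k(D)\ge\zeta_{k'}(D').
\end{equation}
Indeed, call these points $\zeta,\zeta'$ and suppose $\zeta<\zeta'$. Then $[\zeta,\zeta']\subset K_k\cap K_{k'}$, and on this interval $f_k'(D;\cdot)\le f_{k'}'(D';\cdot)$ term by term. Hence
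\[
f_k(D;\zeta')-f_k(D;\zeta)\le f_{k'}(D';\zeta')-f_{k'}(D';\zeta)\le0 ,
\]
which contradicts the uniqueness of the minimizer.

For a vector $p=(p_1\le\dots\le p_{N+1})$, let $m(p)$ have components $M_a(p_a)$, and let $F_k(p)$ be the left-hand side of \eqref{eq:var}. Note that $M(q)-m(p)\in\cC_k$ for $q\in[p_k,p_{k+1}]$.

\begin{lemma}\label{lem:mono}
Let $p\le p'$ be two such vectors with $p_a=p_a'$.
\begin{itemize}
\item If $a=1$, then $F_1(p')\ge F_1(p)+\kappa|m(p')-m(p)|$.
\item If $1<a\le N$, then $F_{a-1}(p')-F_a(p')\le F_{a-1}(p)-F_a(p)$.
\item If $a=N+1$, then $F_N(p')\le F_N(p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $d=m(p')-m(p)$, so that $d\ge0$ and $d_a=0$. For $a=1$, the range of $q$ grows and $-f_1(d;z)\ge\kappa|d|$. For $a=N+1$, the range shrinks and $-f_N(d;z)\le0$.

Let $1<a\le N$. Choose a maximizer $q$ for $F_{a-1}(p')$ and a maximizer $q'$ for $F_a(p)$. Then $q\le p_a\le q'$. Moreover $q$ is allowed in $F_{a-1}(p)$, and $q'$ is allowed in $F_a(p')$. So it suffices to show that
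\[
\Gamma_{a-1}(M(q)-\mu)-\Gamma_a(M(q')-\mu),\qquad \mu=m(p)+\theta d,
\]
is non-increasing in $\theta\in[0,1]$. We may assume $d\ne0$. The two arguments stay in $\cC_{a-1}$ and $\cC_a$, and each vanishes for at most one $\theta$. Elsewhere their minimizers satisfy $\zeta\ge\zeta'$ by \eqref{eq:zeta}. The derivative is $f_a(d;\zeta')-f_{a-1}(d;\zeta)$, which is non-positive by \eqref{eq:sign}.
\end{proof}

Let $p$ and $p'$ both solve \eqref{eq:var}, with the same $\xi$ and with $p_1\le p_1'$. Let $\underline p$ be their componentwise minimum. For each $a$, we apply Lemma \ref{lem:mono} to $\underline p$ and to whichever of $p,p'$ has the same $a$th component. This gives
\[
t-\kappa|m(p)-m(\underline p)|\ \ge\ F_1(\underline p)\ \ge\ F_2(\underline p)\ \ge\dots\ge\ F_N(\underline p)\ \ge\ t .
\]
Hence $m(p)=m(\underline p)\le m(p')$. The two vectors have the same sum, so they are equal.

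The conditions imposed at the start of section \ref{sec:limit} hold on events whose probability tends to one. So a solution exists, it is unique, and $L^{-1}h^L(\lfloor L\xi\rfloor,Lt)$ converges to it in probability. The heights are Lipschitz in space, and their variation in time is bounded by Poisson processes. Therefore $m$ is Lipschitz and the convergence is locally uniform. This proves (i) and (ii).

\subsection{The conservation laws}

Fix $(\xi,t)$ and the corresponding $q_k,\zeta_k$. By \eqref{eq:allp} and \eqref{eq:crit}, the function
\[
(\xi',t')\mapsto\Gamma_k\big(M(q_k)-m(\xi',t')\big)-t'
\]
is maximal at $(\xi,t)$. Wherever the partial derivatives of $m$ exist, it follows that
\[
f_k(\partial_\xi m;\zeta_k)=0,\qquad f_k(-\partial_tm;\zeta_k)=1 .
\]
The vector $\rho=\partial_\xi m$ is a probability vector, and $\sum_a\partial_tm_a=0$. So $\rho\in\Omega$, $z_k(\rho)=\zeta_k\in K_k$, and $\partial_tm=-J(\rho)$ almost everywhere. This is \eqref{eq:pde}. Letting $\delta\to0$ gives the bounds on $z_k(\rho)$.

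To prove \eqref{eq:oleinik}, let $m,q,\zeta$ and $m',q',\zeta'$ correspond to $\xi<\xi'$, for the same $k$ and $t$. Then $m\le m'$. We claim that $q\le q'$. Suppose not, and put
\[
D=M(q')-m',\qquad d=M(q)-M(q')\ge0,\qquad d'=m'-m\ge0 .
\]
All vectors between $D$ and $D+d+d'$ lie in $\cC_k$. The derivative of $\Gamma_k$ in the direction $d$ is $f_k(d;\zeta_k(\cdot))$, which is non-increasing there by \eqref{eq:zeta}. Hence
\[
2t=\Gamma_k(D)+\Gamma_k(D+d+d')\le\Gamma_k(M(q)-m')+\Gamma_k(M(q')-m).
\]
By \eqref{eq:allp}, both terms on the right equal $t$. This contradicts the maximality of $q'$.

If $\zeta'>\zeta$, we now use \eqref{eq:crit} and the bound $f_k''(M(q)-m;\cdot)\ge\kappa t$ to get
\[
0=f_k'(M(q')-m';\zeta')\ge f_k'(M(q)-m;\zeta')-f_k'(m'-m;\zeta')\ge\kappa t(\zeta'-\zeta)-C(\xi'-\xi).
\]
This completes the proof of Theorem \ref{thm:hydro}.

The theorem also holds on a ring of $L$ sites, with periodic $\rho^0$. For a small fixed $\varepsilon$, the process on an arc of length $L/2$ can be coupled with a process on $\Z$ up to time $\varepsilon L$, outside an event of exponentially small probability. By (iii), the profile at that time satisfies the hypothesis again. We iterate, using the Markov property on the ring and on $\Z$.

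\subsection{Uniform states}

Let $\rho^0=\rho$ be constant, with positive components. By (iii) and Lemma \ref{lem:lin}, $m=\rho\xi-Jt$. Put $E_k=J-\lambda_k\rho$, so that
\[
f_k(E_k;z_k)=1,\qquad f_k'(E_k;z_k)=0 .
\]
Equation \eqref{eq:crit} gives $D(q_k)=tE_k$. So $E_k\in\cC_k$, and in particular $\sigma>0$. The velocities $v_a=J_a/\rho_a$ of the species therefore interlace with the speeds:
\begin{equation}\label{eq:interlace}
v_1>\lambda_1>v_2>\lambda_2>\dots>\lambda_N>v_{N+1}.
\end{equation}
Only strictness remains to be checked. Suppose $v_{k+1}=\lambda_k$. If $k=N$, then $E_k\ge0$, which contradicts the two equations above. If $k<N$, then $f_k(E_k;\cdot)=f_{k+1}(E_k;\cdot)$ is strictly convex, with minimum $1$ at $z_k$. But it also equals $1$ at $z_{k+1}\ne z_k$. The case $v_k=\lambda_k$ is symmetric. Thus the system is strictly hyperbolic at $\rho$, and $E_k$ lies in the interior of $\cC_k$.

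\section{Fluctuations of the normal modes}\label{sec:fluct}

We prove Theorem \ref{thm:kpz}. The idea is to use \eqref{eq:comp} up to a time $s$ slightly smaller than $t$, and Proposition \ref{prop:micro} from $s$ to $t$, in the spirit of slow decorrelation \cite{CFP}. We set
\[
\tau=t^{0.9},\qquad s=t-\tau .
\]
All estimates below hold with probability tending to one. Since $z_k$ is interior to $K_k$, Taylor's formula gives, for nonzero $D\in\cC_k$,
\begin{equation}\label{eq:taylor}
|\zeta_k(D)-z_k|\le C\frac{|f_k'(D;z_k)|}{|D|},\qquad
\kappa\frac{f_k'(D;z_k)^2}{|D|}\le f_k(D;z_k)-\Gamma_k(D)\le C\frac{f_k'(D;z_k)^2}{|D|}.
\end{equation}

\subsection{A rough bound}

For $r\in\{s,t\}$ and all $i=O(t)$, we claim that
\begin{equation}\label{eq:rough}
h(i,r)=\rho i-Jr+O(t^{0.502}).
\end{equation}
Let $\mu=h(i,r)$, and let $k$ be arbitrary. The bond $j$ in (A) is $O(t)$. Since $f_k(\rho;z_k)=0$, (A) gives $f_k(\mu;z_k)+r\le t^{0.502}$.

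For the opposite bound, choose $p$ with $f_k'(\rho p-\mu;z_k)=0$. By Theorem \ref{thm:hydro}, $\rho p-\mu=rE_k+o(t)$, and all components of this vector have order $t$. Hence
\[
(1-t^{-0.4985})(\rho p-\mu)\preceq h(\lfloor p\rfloor,0)-\mu ,
\]
and (B) gives $f_k(\mu;z_k)+r\ge-t^{0.502}$. Lemma \ref{lem:lin} now yields \eqref{eq:rough}.

\subsection{From time $s$ to time $t$}

We fix $k$ and drop it from $f,\Gamma,z,\lambda,E$. Let $m$ be an integer vector with $m=-tE+O(1)$, and let $m'=h(\lfloor\lambda t\rfloor,t)$. Write $\Phi=\Phi(\lfloor\lambda t\rfloor,t)$. Then
\[
m'-m=O(t^{0.502}),\qquad f(m'-m;z)=\Phi+O(1).
\]
For $\mu$ on the segment from $m$ to $m'$ and $j=O(t)$, we have
\begin{equation}\label{eq:Dj}
h(j,s)-\mu=\tau E+(j-\lambda s)\rho+O(t^{0.502}).
\end{equation}
Let $Y(\mu)$ be the maximum of $\Gamma(h(j,s)-\mu)$ over the window of $\mu$ at time $s$. This window lies in $|j-\lambda s|\le C\tau$ and contains $|j-\lambda s|\le\kappa\tau$. By \eqref{eq:taylor}, $Y(\mu)=\tau+O(t^{0.502})$, and the maximum is attained where $|j-\lambda s|\le t^{0.71}$. For these $j$ the minimizer $\zeta$ is $z+O(t^{-0.19})$, so it is a critical point. Integrating the differential of $\Gamma$ along the segment, we get
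\[
Y(m)=Y(m')+f(m'-m;z)+O(t^{0.312}).
\]
Proposition \ref{prop:micro}, applied from time $s$, gives $|Y(m')-\tau|\le\tau^{0.34}$. Therefore
\begin{equation}\label{eq:Y}
s+Y(m)=t+\Phi+O(t^{0.32}).
\end{equation}

Consider the words $W_s^\pm$ for the target $m$, equipped with independent weights. We claim that
\begin{equation}\label{eq:TY}
T(W_s^+)\ge Y(m)-t^{0.32},\qquad T(W_s^-)\le Y(m)+t^{0.32}.
\end{equation}
The first bound is Lemma \ref{lem:tails}(b) for the maximizing bond. For the second, Lemma \ref{lem:tails}(a) takes care of the rectangles at the bonds of the window.

Let $j$ be another bond whose rectangle is not empty. By \eqref{eq:Dj} and the monotonicity of $h$, we have $j-\lambda s=O(\tau)$. So $D=h(j,s)-m$ has components $\tau\rho_a(v_a-v)+o(\tau)$, where $v=\lambda-(j-\lambda s)/\tau$. By \eqref{eq:interlace}, $D\in\cC_l$ for some $l\ne k$. The vector $[D]_k$ is obtained by deleting the components on which the cones $\cC_k$ and $\cC_l$ disagree, so it lies in both cones. Equation \eqref{eq:taylor} for the index $l$ gives
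\[
\Gamma_l([D]_k)\le\Gamma_l(D)-\kappa|D-[D]_k|\le\tau-\kappa\tau(v-\lambda_l)^2-\kappa|D-[D]_k|+o(\tau).
\]
When $v$ is close to $\lambda_l$, every deleted component has order $\tau$, by \eqref{eq:interlace}. So the right-hand side is always at most $(1-\kappa)\tau$. Lemma \ref{lem:tails}(a) for the index $l$ completes the proof of \eqref{eq:TY}.

\subsection{From time $0$ to time $s$}

We combine \eqref{eq:comp}, \eqref{eq:Y} and \eqref{eq:TY}. For every $\theta\in\R$ and $\varepsilon>0$,
\[
\PP\Big(\frac{T(W_0^-)-t}{t^{1/3}}>\theta+\varepsilon\Big)-o(1)\ \le\ \PP\Big(\frac{\Phi}{t^{1/3}}>\theta\Big)\ \le\ \PP\Big(\frac{T(W_0^+)-t}{t^{1/3}}>\theta-\varepsilon\Big)+o(1).
\]
Let $\ell=\lfloor t^{0.7}\rfloor$. For a bond of the initial window with $|j|>\ell$, \eqref{eq:taylor} gives
\[
\Gamma(h(j,0)-m)\le t+O(|j|^{0.501})-\kappa j^2/t\le t-\kappa t^{0.4}.
\]
By Lemma \ref{lem:tails}(a), these bonds may be discarded in the upper bound. In the lower bound, discarding bonds only decreases $T$. On both sides we are left with a word as in the following lemma, which is proved in appendix \ref{app:kpz}. Theorem \ref{thm:kpz} follows.

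\begin{lemma}\label{lem:kpz}
Let $W=U\eta_{-\ell+1}(0)\cdots\eta_\ell(0)V$, where the letters of $U$ are low and those of $V$ are high. Suppose that the rectangle at bond $0$ has vector $tE+O(1)$. Then $t^{-1/3}(T(W)-t)$ converges in law to \eqref{eq:limit}.
\end{lemma}

\section{Concluding remarks}\label{sec:conc}

We have derived the system \eqref{eq:pde} from the TASEP with rates $x_a-y_b$, and found the one-point fluctuations of its normal modes. The $N$ families of waves decouple once time is regarded as a function of the height vector, and each family is then governed by its own last passage problem.

Several questions remain. Nonlinear fluctuating hydrodynamics predicts that different modes are asymptotically independent, whereas our comparison treats one mode at a time. To apply Theorem \ref{thm:kpz} to stationary states that are not product measures, such as the infinite-volume limits of those in \cite{AM}, one needs an invariance principle for their heights. Finally, Lemma \ref{lem:swap} depends on the form $x_a-y_b$. Partially asymmetric rates, and arbitrary rates with $N\ge3$, are outside the scope of the method.

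\appendix

\section{Proof of Lemma \ref{lem:tails}}\label{app:tails}

(a) We use the identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen \cite{Rains,EJS}. Let $\zeta,\zeta+\theta\in I_k$ with $\theta>0$. Add to the rectangle a first row with rates $\zeta-y_b$ and a first column with rates $x_a-\zeta$, with weight zero in the corner. The passage time becomes $S_1+S_2\ge G(D)$. Here $S_1$ is the weight of the added row, and $S_2$ is the sum of the increments of the passage time along the last column. By Burke's property (see \cite{EJS2} for these rates), the increments are independent exponential variables of rates $x_a-\zeta$.

Now change the rates of the added row to $\zeta+\theta-y_b$. This does not affect $G(D)$, and the density of the new law is $e^{-\theta S_1}\prod(\zeta+\theta-y_b)/(\zeta-y_b)$. Hence
\[
\EE\,e^{\theta G(D)}\le\prod_{\text{columns}}\frac{\zeta+\theta-y_b}{\zeta-y_b}\prod_{\text{rows}}\frac{x_a-\zeta}{x_a-\zeta-\theta}
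=\exp\int_\zeta^{\zeta+\theta}f_k(D;w)\,dw .
\]
With $\zeta=z-\theta/2$, the integral is at most $\theta f_k(D;z)+C\theta^3L$. Take $\theta=\kappa L^{-1/3}$ and apply Markov's inequality.

(b) We may assume $D'\ne0$. Put $\alpha_a=D_a'/(x_a-z)^2$ for low $a$, and $\beta_b=|D_b'|/(z-y_b)^2$ for high $b$. The hypothesis says that $\sum\alpha_a=\sum\beta_b=:S$. For each pair $(a,b)$, form a block with
\begin{equation}\label{eq:blocks}
A=\frac{\alpha_a\beta_b}{S}(x_a-z)^2\ \text{ rows }a,\qquad B=\frac{\alpha_a\beta_b}{S}(z-y_b)^2\ \text{ columns }b,
\end{equation}
rounded down. These blocks use at most $|D'_a|$ letters of each species $a$. We order the rows and the columns so that the blocks follow each other along the diagonal. Then $G(D)$ is at least the sum of their passage times.

Each block is homogeneous, and its aspect ratio lies in a fixed compact subset of $(0,\infty)$. By \cite[Proposition 1.4]{J00} and \cite[Theorem 2]{LR}, outside an event of probability $Ce^{-\kappa r}$, its passage time is at least
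\[
\frac{(\sqrt A+\sqrt B)^2}{x_a-y_b}-rL^{1/3}=\frac A{x_a-z}+\frac B{z-y_b}-rL^{1/3}.
\]
The main terms add up to $f_k(D';z)$. \qed

\section{Proof of Lemma \ref{lem:kpz}}\label{app:kpz}

For a cell $v$, let $D(v)\in\cC_k$ count the rows and columns from $v$ to the last cell $v_*$. Let $G(v,v')$ be the passage time from $v$ to $v'$. We define
\[
X(v)=\frac{f'(D(v);z)}{2t^{2/3}},\qquad \cL_t(v,v')=\frac{G(v,v')-f(D(v)-D(v');z)}{t^{1/3}}.
\]
All weights are $O(\log t)$ with high probability, so counting a cell twice is harmless. The first cell $v_j$ of the rectangle at bond $j$ has $D(v_j)=tE+h(j,0)+O(1)$. Hence $X(v_j)=\chi j/(2t^{2/3})+o(1)$, and
\begin{equation}\label{eq:TW}
t^{-1/3}(T(W)-t)=\max_{|j|\le\ell}\big\{t^{-1/3}\Phi(j,0)+\cL_t(v_j,v_*)\big\}+o(1).
\end{equation}

Write $\Delta=D(v)-D(v')$. Lemma \ref{lem:tails} and \eqref{eq:taylor} show that with high probability, for all pairs of cells with $v$ before $v'$,
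\begin{equation}\label{eq:pairs}
t^{1/3}\cL_t(v,v')\le-\kappa\frac{f'(\Delta;z)^2}{|\Delta|}+|\Delta|^{1/3}t^{0.001}.
\end{equation}
They also give $t^{1/3}\cL_t(v,v')\ge-|\Delta|^{1/3}t^{0.001}$ when $f'(\Delta;z)=O(1)$ and $|\Delta|\ge t^{1/2}$. Since $\Phi(j,0)=O(t^{0.351})$, a path through a cell with $|X|>t^{0.04}$ contributes at most $-\kappa t^{0.08}$ to \eqref{eq:TW}. We discard such paths.

Order $U$ and $V$ so that the last rows and columns carry, along the diagonal, the blocks \eqref{eq:blocks} of the vector $(1-Ct^{-0.3})tE$. Every block has size of order $t$, and only $O(t^{0.7})$ rows and columns come before the blocks. On the diagonal of each block we have $X=O(t^{-2/3})$. The cells with $|X|\le t^{0.04}$ therefore lie within distance $O(t^{0.71})$ of these diagonals. In each block take two antidiagonal segments made of such cells, at distance $t^{0.9}$ from its first and last corners. Every remaining path crosses all the segments. They divide it into pieces of two kinds.

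\emph{Inside a block.} The weights are identically distributed here. By \cite{DV}, $\cL_t$, regarded as a function of $X=X(v)$ and $X'=X(v')$, converges in law, uniformly on compact sets, to the directed landscape $\cL(X,0;X',\sigma_{ab})$. The duration $\sigma_{ab}$ is the limit of $f''/(2t)$ evaluated on the vector of the block. The normalization is fixed by the one-point asymptotics of \cite{J00}, which in our notation read
\[
G\simeq f-\frac{(f')^2}{2f''}+\Big(\frac{f''}2\Big)^{1/3}\,\mathrm{TW}_{\mathrm{GUE}}.
\]
Different blocks are independent of each other and of the initial configuration, and $\sum\sigma_{ab}=\sigma$. By \cite[Theorem 4.2]{BGZ}, the supremum of $\cL_t+\kappa(X-X')^2$ over a unit square in $(X,X')$ has an exponential upper tail, uniformly in the square and in $t$. A union bound gives
\[
\cL_t\le C_t+|X|+|X'|-\kappa(X-X')^2,\qquad\text{with $C_t$ tight.}
\]

\emph{At a junction.} These are the pieces from $v_j$ to the first segment, between two blocks, and from the last segment to $v_*$. For them $|\Delta|$ has order $t^{0.9}$. So \eqref{eq:pairs} gives $\cL_t\le t^{-0.03}-\kappa t^{0.1}(X-X')^2$, while $\cL_t\ge-t^{-0.03}$ when $X-X'=O(t^{-2/3})$.

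Taking all crossing points near $X=0$ shows that \eqref{eq:TW} is bounded below in probability. The upper bounds above, the hypothesis on $\hh_t$, and $X(v_*)=o(1)$ then show that the crossing points of the best path have tight coordinates $X$. They also show that the two ends of each junction differ by $o(1)$. The junctions thus contribute nothing in the limit. By the composition law of the directed landscape \cite{DOV}, the expression \eqref{eq:TW} converges in law to $\max_X\{\hh(X)+\cL(X,0;0,\sigma)\}$, which is \eqref{eq:limit}. \qed

\end{document}
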